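# Optimal stability for affine isoperimetric inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every dimension, the optimal Banach–Mazur stability modulus for the Blaschke–Santaló inequality, the Petty projection inequality, the Milman–Yehudayoff inequalities, the affine isoperimetric inequality and the $L_p$ Busemann–Petty centroid inequality. We also prove sharp quadratic stability in symmetric difference. No symmetry or smoothness is assumed. Finally, we show that the affine Pólya–Szegő deficit of any function is comparable to the Euclidean deficit of a linear image. This gives sharp stability for the affine Sobolev–Zhang, Faber–Krahn and isocapacitary inequalities.

## 1. Introduction

Let $n\ge2$, let $B$ be the unit ball, and put $\omega_n=|B|$. Let $\sigma$ be the uniform probability measure on $S=S^{n-1}$. Unmarked integrals and norms on $S$ refer to $\sigma$. We write $h_K,\rho_K,S_K$ for the support function, radial function and surface area measure of $K$. Constants $c,C>0$ depend only on $n$, and on $p,q$ when these occur. Standard facts of convex geometry are taken from [Sch].

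For a convex body $K$ with affine surface area $\Omega(K)$, define

$$\delta_S(K)=1-\frac{|K|\min_x|(K-x)^\circ|}{\omega_n^2},\qquad 
\delta_\Omega(K)=1-\frac{\Omega(K)^{n+1}}{n^{n+1}\omega_n^2|K|^{n-1}},$$

$$\delta_k(K)=1-\Big(\frac{|K|}{\omega_n}\Big)^k\int_{G_{n,k}}\Big(\frac{|P_FK|}{\omega_k}\Big)^{-n}dF,\qquad 1\le k\le n-1 .$$

Here $P_F$ is orthogonal projection and $dF$ is the invariant probability measure. These deficits are affine invariant and nonnegative, and they vanish exactly on ellipsoids. For $\delta_S$, $\delta_\Omega$ and $\delta_{n-1}$, these are the Blaschke–Santaló, affine isoperimetric and Petty projection inequalities. For general $k$, invariance is due to Grinberg [Gr], and the inequality with its equality cases to Milman and Yehudayoff [MY]. It is classical that $\delta_\Omega\ge\delta_S$.

For $1\le p<\infty$, a measure $\nu$ and a function $g$ on $S$, put

$$\mathcal C\nu(\xi)=\frac{\int|\xi\cdot\theta|^p\,d\nu(\theta)}{\int|\theta_1|^p\,d\sigma(\theta)},\qquad \mathcal Cg=\mathcal C(g\sigma).$$

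The $L_p$ centroid body of a star body $M$ is defined by $h_{\Gamma_pM}^p=\frac{\omega_n}{|M|}\mathcal C(\rho_M^{n+p})$. The operator $\Gamma_p$ commutes with invertible linear maps. The $L_p$ Busemann–Petty inequality [LYZ00] says that

$$\delta_{\Gamma,p}(M)=|\Gamma_pM|/|M|-1\ge0,$$

with equality exactly for origin-symmetric ellipsoids.

We measure the distance to ellipsoids $E$ by

$$d(K)=\inf\{\log\lambda: x+E\subset K\subset y+\lambda E\},\qquad A(K)=\inf_{|E|=|K|}\frac{|K\triangle E|}{|K|}.$$

### Previous results

- **Blaschke–Santaló and affine isoperimetric inequalities.** For $n\ge3$, Böröczky [B10] proved the first stability estimates. Ball and Böröczky [BB] obtained $d\le C\delta_S^{1/(3(n+1))}$ up to a logarithm. Both papers observe that the exponent cannot exceed $2/(n+1)$. For *symmetric* bodies, Böröczky, Patsalos and Saroglou [BPS] recently proved $\delta_\Omega\ge\delta_S\ge cA^2$, which gives the lower bound $c\,d^{n+1}$. In the plane, Ivaki [I15] obtained $\delta_S\ge cd^4$, and $\delta_S\ge cd^2$ for symmetric bodies; see also [BM].
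- **Projection inequalities.** Böröczky [B13] proved $\delta_{n-1}\ge c\,d^{1680n}$ and showed that the exponent must be at least $(n+1)/2$. I know of no quantitative result for $2\le k\le n-2$.
- **Centroid inequality.** For symmetric convex bodies, $\delta_{\Gamma,p}\ge c\,d^{840(n+p)}$ by Marín Sola [MS], who extended Nguyen's argument [Ng] for $p=1$. See [I16] for the plane.
- **Functional inequalities.** Non-sharp stability for the affine Pólya–Szegő and $BV$ Sobolev inequalities appears in [Wa, Ng]. For the affine Faber–Krahn and isocapacitary inequalities with $p\ne2$, the best remainder is $A^{1680(n+p)}$ [MS]. Sharp stability for the affine $L^p$ Sobolev inequality is known when $1<p<n$ [FLZ, FLY].

### New results

Call $K$ *normalized* if $|K|=\omega_n$, $\int_Kx\,dx=0$, and $\int_Kx\otimes x\,dx$ is a multiple of the identity. Every convex body has a normalized affine image $\tilde K$, unique up to orthogonal maps. Set

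$$\tau(K)=\|\rho_{\tilde K}-1\|_{H^1},\qquad\text{where } \|u\|_{H^1}^2=\int(u^2+|\nabla u|^2).$$

**Theorem 1.** For every convex body $K$ and every $\delta\in\{\delta_S,\delta_1,\dots,\delta_{n-1}\}$,
$$c\,\tau(K)^2\le\delta(K)\le C\,\tau(K)^2 .$$

In particular, all these deficits are comparable to one another. Next define

$$\Psi_m(t)=\begin{cases}t^2,&m\le2,\\ t^2/\log(e+1/t),&m=3,\\ t^{(m+1)/2},&m\ge4.\end{cases}$$

**Theorem 2.** Every convex body $K$ satisfies the following.

(a) $\delta_S(K)\ge c\Psi_n(d(K))$, and $\delta_k(K)\ge c\Psi_n(d(K))$ for $1\le k\le n-1$.

(b) $\delta_\Omega(K)\ge c\Psi_{n-2}(d(K))$.

(c) $\delta_{\Gamma,p}(K)\ge c\,d(K)^{(n+3)/2}$ if $0\in\operatorname{int}K$.

(d) Each of these deficits is at least $cA(K)^2$. For $\delta_{\Gamma,p}$ this holds for all star bodies.

Every bound is optimal: its reverse holds, with another constant, along a family of non-ellipsoidal symmetric convex bodies tending to $B$.

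Thus the exponent $2/(n+1)$ in the Blaschke–Santaló inequality is attained for all $n\ge4$. For $n=3$ it fails by exactly a logarithm.

For the functional result, let $f\in L^1_{\rm loc}(\mathbb R^n)$ be nonzero, with $|\{|f|>t\}|<\infty$ for all $t>0$. Assume that $\nabla f\in L^p$, or, if $p=1$, that $Df$ is a finite measure. Let $\nu_f$ be the image of $|\nabla f|^pdx$ under $\nabla f/|\nabla f|$. For $p=1$, use the polar decomposition of $Df$. Put

$$\mathcal E(\nu)=\Big(\int(\mathcal C\nu)^{-n/p}\Big)^{-p/n},\qquad \mathcal E_p(f)=\mathcal E(\nu_f),\qquad I_p(f)=\nu_f(S).$$

So $I_p$ is the Dirichlet energy, and $\mathcal E_p$ is the $p$th power of the $SL(n)$-invariant energy of [Zh, LYZ02]. Let $f^\star$ be the symmetric decreasing rearrangement of $|f|$. The affine Pólya–Szegő principle [CLYZ] states that $\mathcal E_p(f)\ge I_p(f^\star)$.

**Theorem 3.** For $1\le p<\infty$ and every such $f$,
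$$c\Big(\min_{T\in SL(n)}I_p(f\circ T)-I_p(f^\star)\Big)\le\mathcal E_p(f)-I_p(f^\star)\le\min_{T\in SL(n)}I_p(f\circ T)-I_p(f^\star).$$

Euclidean stability theorems therefore transfer to the affine setting without loss of exponent. Write $n'=n/(n-1)$, and let $D^\star$ be the centered ball of volume $|D|$.

**Corollary 4.** The following hold, and the exponent $2$ is optimal in each.

(i) If $D$ has finite perimeter and $0<|D|<\infty$, then
$$\mathcal E_1(1_D)\ge n\omega_n^{1/n}|D|^{1/n'}\big(1+cA(D)^2\big).$$

(ii) If $f\in BV(\mathbb R^n)$ and $\|f\|_{L^{n'}}=1$, then
$$\mathcal E_1(f)\ge n\omega_n^{1/n}+c\inf_{a\in\mathbb R,\ E\text{ ellipsoid}}\Big(\int_{\mathbb R^n}|f-a1_E|^{n'}dx\Big)^2 .$$

(iii) Let $p>1$, $q\ge1$ and $1/q>1/p-1/n$. For bounded open $D\neq\emptyset$, put $\Lambda(D)=\inf\{I_p(f):f\in W_0^{1,p}(D),\ \|f\|_{L^q}=1\}$. Define $\Lambda^{\rm aff}$ with $\mathcal E_p$ in place of $I_p$. Then
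$$\Lambda^{\rm aff}(D)\ge\big(1+cA(D)^2\big)\Lambda(D^\star).$$
The same holds for $1<p<n$ and compact $D$ of positive volume if the infima are taken over $f\in C_c^\infty(\mathbb R^n)$ with $f\ge1$ on $D$.

Our constants come from compactness and are not explicit.

### Method

The scheme comes from Wei and Wu's work on a two-power affine Hardy–Littlewood–Sobolev inequality [WW]. An affine functional is a nonlinear mean of directional quantities whose ordinary mean is the Euclidean functional. After normalizing by an ellipsoid, the two differ to second order by a variance. This expansion can be made at an intrinsic scale $\tau^2$, without smoothness.

In [WW], Christ's quantitative Riesz rearrangement theorem eliminates the variance. Here we show that the variance consumes at most a fixed fraction, less than one, of the Euclidean deficit. For bodies we use a maximal function estimate and the Alexandrov–Fenchel inequality. For functions we test the anisotropic Pólya–Szegő inequality with a body built from the directional energies. The perimeter expansion below and the moduli $\Psi_n$ go back to Fuglede's Euclidean work [Fu].

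## 2. Bodies near the ball

For a convex body $K$ with $0\in\operatorname{int}K$, write

$$h=h_K=1+w,\qquad \rho=\rho_K=1+u,\qquad \eta=\|u\|_\infty=\|w\|_\infty .$$

The last equality holds because $h$ and $\rho$ have the same maximum and the same minimum. Also $h\ge\rho$.

**Lemma 5.** If $\eta\le1/2$, then $|\nabla h|+|\nabla\rho|\le C\sqrt\eta$ a.e. Hence each of $|u|,|w|$ is at least $3\eta/4$ on some cap of radius $c\sqrt\eta$.

*Proof.* The point $h(\theta)\theta+\nabla h(\theta)$ lies in $K$, so $|\nabla h|^2\le(\max h)^2-(\min h)^2$. Apply the same estimate to $h_{K^\circ}=1/\rho$. ∎

The next lemma replaces control of second derivatives.

**Lemma 6.** If $\eta\le1/2$, then $\int(h-\rho)\le C\int|\nabla\rho|^2$.

*Proof.* Let $g=1/\rho$, and fix $y\in S$ where $g$ is differentiable. For $x\in y^\perp$, put $\theta(x)=(y+x)/|y+x|$ and
$$\Phi(x)=\|y+x\|_K=|y+x|\,g(\theta(x)).$$
The function $\Phi$ is convex, and $\Phi(0)=1/\rho(y)$. Its minimum is $1/h(y)$, attained at some $x_0$ with $|x_0|\le4$. At points of differentiability,
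$$\nabla\Phi(x)=g(\theta(x))\frac{x}{\sqrt{1+|x|^2}}+P_{y^\perp}\nabla g(\theta(x)).$$

Suppose $x_0\ne0$. Convexity gives $\nabla\Phi(x)\cdot(x_0-x)\le0$. On the ball $|x-x_0/2|\le|x_0|/4$ we have
$$x\cdot(x_0-x)\ge\tfrac3{16}|x_0|^2,\qquad |x_0-x|\le|x_0|.$$
Hence $|\nabla g(\theta(x))|\ge c|x_0|$ a.e. on this ball. Its image under $\theta$ has measure at least $c|x_0|^{n-1}$ and lies in the cap of radius $|x_0|$ about $y$. Therefore
$$|x_0|\le C\,\mathcal M|\nabla g|(y),$$
where $\mathcal M$ is the Hardy–Littlewood maximal operator on $S$. This is trivial if $x_0=0$.

By convexity again,
$$\frac1{\rho(y)}-\frac1{h(y)}\le|\nabla\Phi(0)||x_0|\le C|\nabla g(y)|\,\mathcal M|\nabla g|(y).$$
Integrate, and use the $L^2$ boundedness of $\mathcal M$ together with $1/2\le\rho\le h\le3/2$. ∎

Let $\mathsf V$ be the mixed volume divided by $\omega_n$, extended multilinearly to differences of support functions. For such a difference $f$ and an $(n-2)$-tuple $\mathcal K$ of convex bodies, the Alexandrov–Fenchel inequality gives

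$$\mathsf V(f,f,\mathcal K)\,\mathsf V(1,1,\mathcal K)\le\mathsf V(f,1,\mathcal K)^2.\tag{1}$$

Indeed, (1) is unchanged when a constant is added to $f$, and a smooth $f$ plus a large constant is a support function. The general case follows by approximation.

Put $W_j=\mathsf V(h[j],1[n-j])$, where $[j]$ denotes repetition. The sequence $W_j^{1/j}$, $1\le j\le n$, is nonincreasing. If $K$ is normalized, then $W_0=W_n=1$, $W_1=\int h$ and $\int\rho\le1$. So for normalized $K$ with $\eta\le1/2$, Lemma 6 gives

$$1\le W_j\le1+C\tau^2,\qquad \|w-u\|_2^2\le C\eta\tau^2.\tag{2}$$

Let $\lambda_\ell=\ell(\ell+n-2)$ be the eigenvalue of $-\Delta$ on spherical harmonics of degree $\ell$. Let $R_kf(F)$ be the average of $f$ over $S\cap F$. We recall a standard spectral bound.

**Lemma 7.** If $\int f=0$, then $\|R_kf\|_{L^2(G_{n,k})}^2\le\frac{n-k}{k(n-1)}\|f\|_2^2$.

*Proof.* For $k=1$ this is Jensen's inequality. Let $k\ge2$. By rotation invariance and the addition formula, $R_k^*R_k$ acts on degree $\ell$ by the scalar $\mu_\ell=\mathbb EP_\ell(t)$. Here $P_\ell$ is the zonal polynomial of $S^{n-1}$ with $P_\ell(1)=1$, and $t$ is a coordinate of a uniform point of $S^{k-1}$. Thus $\mu_\ell=0$ for odd $\ell$. Moreover,
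$$P_{2m}(t)={}_2F_1\big(-m,m+\tfrac n2-1;\tfrac{n-1}2;1-t^2\big),\qquad \mathbb E(1-t^2)^j=\frac{((k-1)/2)_j}{(k/2)_j}.$$
The Pfaff–Saalschütz formula gives
$$\mu_{2m}=\prod_{j=0}^{m-1}\frac{(2j+1)(2j+n-k)}{(2j+k)(2j+n-1)}.$$
Every factor is at most $1$, and the first is $\frac{n-k}{k(n-1)}$. ∎

## 3. Proof of Theorem 1

Normalized bodies form a compact set in the Hausdorff metric and satisfy $cB\subset K\subset CB$. In particular, $\tau$ is bounded. On this set $\delta$ is continuous, is at most $1$, and vanishes only at $B$.

Consequently, if $\delta/\tau^2$ tends to $0$ or to $\infty$ along a sequence of normalized bodies $K\ne B$, then $K\to B$. It suffices to show that every such sequence tending to $B$ has a subsequence on which $c\tau^2\le\delta\le C\tau^2$. We suppress the sequence index. By Lemma 5, $u\to0$ in $W^{1,\infty}$, so $\tau\to0$.

**Step 1: the limit profile.** Pass to a subsequence such that $u/\tau\to z$ weakly in $H^1$ and strongly in $L^2$. By (2), also $w/\tau\to z$ in $L^2$.

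Normalization says that $\int\rho^n=1$, and that $\int\rho^{n+\ell}Y=0$ for harmonics $Y$ of degree $\ell=1,2$. Hence
$$\int u=-\frac{n-1}2\int u^2+o(\tau^2),\qquad \int uY=O(\tau^2).$$
So $z$ contains only degrees $\ell\ge3$. Since $\lambda_3=3n+3$, we get $(3n+4)\|z\|_2^2\le\|z\|_{H^1}^2\le1$. Expanding the surface area,
$$\begin{aligned}W_{n-1}&=\int\rho^{n-2}\sqrt{\rho^2+|\nabla\rho|^2}=1+\frac12\int\big(|\nabla u|^2-(n-1)u^2\big)+o(\tau^2)\\&=1+\frac{\tau^2}2\big(1-n\|z\|_2^2\big)+o(\tau^2).\end{aligned}$$
Thus $W_{n-1}\ge1+\tau^2/3$ eventually. Since $W_k\ge W_{n-1}^{k/(n-1)}$, (2) gives

$$c\tau^2\le W_k-1\le C\tau^2\qquad(1\le k\le n-1).\tag{3}$$

**Step 2: a lower bound with the exact constant.** We claim that

$$W_k-1\ge\frac{k(n-k)(n+2)}{n-1}\|z\|_2^2\,\tau^2-o(\tau^2).\tag{4}$$

For $0\le i\le n-2$, let $Q_i(f,g)=\mathsf V(f,g,h[i],1[n-2-i])$. By (2),
$$Q_i(w,1)=W_{i+1}-W_i=O(\tau^2),\qquad Q_i(w,w)=W_{i+2}-2W_{i+1}+W_i=O(\tau^2).$$

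Fix a smooth $\phi$ with $\int\phi=0$. Error terms may depend on $\phi$. With $\mathcal L=-\frac{\Delta}{n-1}-1$, we have $Q_0(w,\phi)=-\int w\mathcal L\phi=O(\tau)$. We prove by induction on $i$ that

$$Q_i(w,\phi)=-\int w\mathcal L\phi+O(\tau^2).\tag{5}$$

Fix $\varepsilon>0$ such that $1\pm\varepsilon\phi$ are support functions bounded below by $1/2$. For $i\le n-3$, apply (1) with $f=w$ and $\mathcal K=(1\pm\varepsilon\phi,\,h[i],\,1[n-3-i])$. This gives
$$Q_i(w,w)\pm\varepsilon\big(Q_{i+1}(w,\phi)-Q_i(w,\phi)\big)\le C\big(Q_i(w,1)\pm\varepsilon Q_i(w,\phi)\big)^2.$$
The right side is $O(\tau^2)$ by the induction hypothesis. Using both signs proves (5) for $i+1$.

By continuity of mixed volumes, $Q_i(\phi,1)\to0$ and $Q_i(\phi,\phi)\to-\int\phi\mathcal L\phi$. So $Q_i(w-\tau\phi,1)=o(\tau)$, and (1) gives $Q_i(w-\tau\phi,w-\tau\phi)\le o(\tau^2)$. Expanding and using (5),
$$\liminf\frac{-Q_i(w,w)}{\tau^2}\ge2\int z\mathcal L\phi-\int\phi\mathcal L\phi .$$

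Take for $\phi$ the partial sums of the harmonic expansion of $z$. On degrees at least $3$ we have $\mathcal L\ge\frac{2(n+2)}{n-1}$. Hence
$$W_{i+2}-2W_{i+1}+W_i\le-\frac{2(n+2)}{n-1}\|z\|_2^2\tau^2+o(\tau^2).$$
A sequence that vanishes at $0$ and $n$ and has second differences at most $-a$ is at least $ak(n-k)/2$ at $k$. Applying this to $W_k-1$ proves (4).

**Step 3: the variance.** For $\delta=\delta_k$, put $X(F)=|P_FK|/\omega_k$. Kubota's formula gives $\int X\,dF=W_k$, and Urysohn's inequality in $F$ gives
$$X\le Z:=(1+R_kw)^k.$$
Both $X$ and $Z$ tend to $1$ uniformly, and $\int(Z-X)\,dF=O(\tau^2)$ by (2). So $\|Z-X\|_2=o(\tau)$, and $(X-1)/\tau\to kR_kz$ in $L^2$. By Lemma 7 and (4),

$$\|X-1\|_2^2\le\frac{k(n-k)}{n-1}\|z\|_2^2\tau^2+o(\tau^2)\le\frac{W_k-1}{n+2}+o(\tau^2).\tag{6}$$

For $\delta=\delta_S$, take $k=1$ and $X=h$ on $S$. Then $\int X=W_1$ and $(X-1)/\tau\to z$, so (6) holds again. In both cases,
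$$1-\int X^{-n}\le\delta\le1-W_k^{-n}.$$
The upper bound is Jensen's inequality. For $\delta_S$, both bounds use $|(K-x)^\circ|=\omega_n\int(h-x\cdot\theta)^{-n}$.

By (3), $\delta\le C\tau^2$. Taylor expansion, (6) and (3) give
$$\begin{aligned}\delta&\ge n(W_k-1)-\frac{n(n+1)}2\|X-1\|_2^2-o(\tau^2)\\&\ge n\Big(1-\frac{n+1}{2(n+2)}\Big)(W_k-1)-o(\tau^2)\ge c\tau^2.\qquad∎\end{aligned}$$

## 4. Proof of Theorem 2(a) and (b)

Let $K$ be normalized. Since $A(K)\le\int|\rho^n-1|\le C\tau$, Theorem 1 proves (d) for $\delta_S$, $\delta_k$ and $\delta_\Omega$.

We have $d(K)\le\min\{C\eta,\log n\}$. By compactness, these deficits are bounded below when $\eta$ is bounded below. So we may assume that $\eta>0$ is small, and prove the bounds with $\eta$ in place of $d(K)$.

**Part (a).** If $|v|\ge\eta/4$ on a cap of radius $c\sqrt\eta$, then

$$\|v\|_{H^1}^2\ge c\Psi_n(\eta).\tag{7}$$

This follows from the Sobolev inequalities on $S$. For $n=2$, use $H^1\subset L^\infty$. For $n=3$, use $\|v\|_r\le C\sqrt r\|v\|_{H^1}$ with $r=\log(1/\eta)$. For $n\ge4$, use $H^1\subset L^{2(n-1)/(n-3)}$. Lemma 5, (7) with $v=u$, and Theorem 1 prove (a).

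**Part (b).** For $n=2$ this follows from (a). Let $N=n-1\ge2$ and $\delta=\delta_\Omega(K)$. By Theorem 1 and (2),
$$\|w\|_2^2+(W_{n-1}-1)\le C\delta .$$

*Step 1: the surface area measure.* Write $\bar S=S_K/(n\omega_n)=f\sigma+\mu_s$, with $\mu_s$ singular, and let $a=n/(n+1)$. Then $\Omega(K)=n\omega_n\int f^a$ (see [Hu]). Since $\bar S$ has mass $W_{n-1}$,
$$\int(af+1-a-f^a)+a\mu_s(S)=aW_{n-1}+1-a-(1-\delta)^{1/(n+1)}\le C\delta .$$
The integrand is at least $c\min\{|f-1|^2,|f-1|\}$. With $g=(f-1)1_{\{f\le2\}}$, we obtain

$$\bar S-\sigma=g\sigma+\mu,\qquad \mu\ge0,\qquad \|g\|_2^2+\mu(S)\le C\delta.\tag{8}$$

*Step 2: an energy inequality.* For $t\ge0$, put $v_t=(|w|-t)_+$ and $\phi=\operatorname{sgn}(w)v_t$. We claim that every convex body with $\eta$ small satisfies

$$\|v_t\|_{H^1}^2\le C\Big|\int\phi\,d(\bar S-\sigma)\Big|+C\int|w|v_t.\tag{9}$$

By weak continuity of $S_K$ and lower semicontinuity of the $H^1$ norm, we may assume that $K$ is smooth with positive curvature.

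Let $H=\nabla^2h+hI$, and let $\mathsf D$ be the mixed discriminant, with $\mathsf D(I,\dots,I)=1$. Put $s_j=\mathsf D(H[j],I[N-j])$, so that $s_0=1$ and $\bar S=s_N\sigma$. For $j<N$, define symmetric tensors $U_j$ by
$$\operatorname{tr}(U_jX)=\mathsf D(X,H[j],I[N-1-j]).$$
These are the normalized Newton tensors of the Codazzi tensor $H$. They are positive definite and divergence free, with $\operatorname{tr}U_j=s_j$ and $U_0=I/N$. Hence

$$s_{j+1}-s_j=\operatorname{div}(U_j\nabla w)+ws_j.\tag{10}$$

Set $e_j=\int_{\{|w|>t\}}U_j\nabla w\cdot\nabla w$ and $y_j=\int\phi ws_j$. Both are nonnegative. Testing (10) with $\phi$ and with $\phi w$ gives
$$\int\phi(s_N-1)=\sum_{j<N}(y_j-e_j),\qquad y_{j+1}\le(1+\eta)y_j+2\eta e_j.$$
Thus $\sum_{j<N}y_j\le Cy_0+C\eta\sum_{j<N}e_j$. For small $\eta$, it follows that
$$e_0\le2\Big|\int\phi(s_N-1)\Big|+Cy_0 .$$
Since $\|v_t\|_{H^1}^2\le Ne_0+y_0$, this proves (9).

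*Step 3: iteration over levels.* Put $G=|g|+|w|$, so that $\|G\|_2^2\le C\delta$. By (8) and (9),
$$\|v_t\|_{H^1}^2\le C\int Gv_t+C\eta\delta .$$
For $t\le\eta/2$, Lemma 5 and (7) bound the left side below by $c\Psi_n(\eta)\ge c\eta\Psi_{n-2}(\eta)$. So either $\delta\ge c\Psi_{n-2}(\eta)$ and we are done, or the last term can be absorbed:

$$\|v_t\|_{H^1}^2\le C\int Gv_t\qquad(0\le t\le\eta/2).\tag{11}$$

Assume (11). Fix $r>2$ with $1/r+1/N>1/2$, and let $r'<2$ be its conjugate. If $v$ vanishes outside a set of measure at most $m$, the Sobolev and Hölder inequalities give

$$\|v\|_r\le Cm^{1/N+1/r-1/2}\|v\|_{H^1}.\tag{12}$$

Let $G^*$ be the decreasing rearrangement of $G$ on $(0,1)$. For $i\ge0$, put
$$m_i=2^{-i},\qquad t_i=\inf\{t\ge0:\sigma(|w|>t)\le m_i\},\qquad b_i=\Big(\frac1{m_i}\int_0^{m_i}G^*(s)^{r'}ds\Big)^{1/r'}.$$
Then $t_0=0$ and $\sigma(|w|>t_i)\le m_i\le\sigma(|w|\ge t_i)$. Hardy's inequality in $L^{2/r'}$ gives $\sum_im_ib_i^2\le C\|G\|_2^2\le C\delta$.

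Hölder's inequality gives $\int Gv_{t_i}\le m_i^{1/r'}b_i\|v_{t_i}\|_r$. So if $t_i\le\eta/2$, then (11) and (12) yield
$$(t_{i+1}-t_i)\,m_{i+1}^{1/r}\le\|v_{t_i}\|_r\le Cm_i^{2/N+1/r}b_i .$$

By Lemma 5, $\sigma(|w|>\eta/2)\ge c\eta^{N/2}$. Hence there is a first index $J$ with $t_J>\eta/2$, and $m_{J-1}\ge c\eta^{N/2}$. Summing and applying Cauchy–Schwarz,
$$\eta^2\le C\Big(\sum_{i<J}m_i^{2/N}b_i\Big)^2\le C\delta\sum_{i<J}m_i^{4/N-1}.$$
The last sum is $O(1)$ for $N\le3$, $O(\log(1/\eta))$ for $N=4$, and $O(\eta^{2-N/2})$ for $N\ge5$. In each case $\delta\ge c\Psi_{n-2}(\eta)$. ∎

## 5. Affine energies and centroid bodies

Fix $1\le p<\infty$. Let $\mathcal I$ be the set of probability measures on $S$ with $\int\theta\otimes\theta\,d\nu=I/n$. As in the optimal Sobolev norm problem of [LYZ06], define
$$\mathcal V(\nu)=\inf\Big\{\int h_L^p\,d\nu:\ L=-L\text{ a convex body},\ |L|=\omega_n\Big\}.$$
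For $\nu\in\mathcal I$ we have $0\le\mathcal V(\nu)\le1$, and $\mathcal E(\nu)\le1$ by Jensen's inequality.

**Proposition 8.** Every $\nu\in\mathcal I$ satisfies
$$\mathcal E(\nu)-\mathcal V(\nu)\ge c\,(1-\mathcal V(\nu)),\qquad 1-\mathcal V(\nu)\ge c\,\|\mathcal C\nu-1\|_2^2 .$$

*Proof.* **Step 1: a spectral gap.** By the Funk–Hecke formula, $\mathcal C$ annihilates odd harmonics and multiplies those of even degree $\ell$ by $\beta_\ell$, where
$$\beta_0=1,\qquad\beta_{\ell+2}=\frac{p-\ell}{n+p+\ell}\beta_\ell.$$
For even $\ell\ge2$, put $a_\ell=\lambda_\ell+p-n$ and $\gamma_\ell=a_\ell\beta_\ell^2$. Then $\gamma_2=p^2/(n+p)$ and
$$\gamma_{\ell+2}=\frac{a_\ell+2(n+2\ell)}{a_\ell}\cdot\frac{(p-\ell)^2}{(p-\ell)^2+(n+2\ell)(n+2p)}\,\gamma_\ell .$$
The factor multiplying $\gamma_\ell$ is less than $1$ exactly when $2(p-\ell)^2<(n+2p)a_\ell$. This holds because $a_\ell\ge\ell^2/2+p$, so that $(n+2p)a_\ell\ge2\ell^2+2p^2$. Hence there is $\kappa\in(0,1)$ with

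$$\gamma_\ell\le\kappa\,\frac{p^2}{n+p}\qquad(\ell\ge4\text{ even}).\tag{13}$$

For continuous $g$ we also have

$$\|\mathcal Cg\|_{H^2}\le C\|g\|_2,\qquad\|\mathcal Cg\|_{C^2}\le C\|g\|_\infty.\tag{14}$$

The first bound follows from $\beta_\ell=O(\ell^{-p-n/2})$ and $p+n/2\ge2$. For the second, consider the Hessian at $\xi\in S$ of the $p$-homogeneous extension of $\mathcal Cg$. If $p>1$, it is a constant multiple of $\int|\xi\cdot\theta|^{p-2}g(\theta)\,\theta\otimes\theta\,d\sigma$. If $p=1$, it is a constant multiple of $\int_{S\cap\xi^\perp}g(\theta)\,\theta\otimes\theta\,d\mathcal H^{n-2}$. Both are continuous in $\xi$ and bounded by $C\|g\|_\infty$.

**Step 2: the local estimate.** Let $g=\mathcal C\nu-1$, with harmonic components $g_\ell$. Since $\nu\in\mathcal I$, only even degrees $\ell\ge4$ occur. Suppose that $\|g\|_\infty\le\varepsilon$, with $\varepsilon$ small. Taylor expansion gives

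$$1-\mathcal E(\nu)=\Big(\frac{n+p}{2p}+O(\varepsilon)\Big)\|g\|_2^2.\tag{15}$$

Put $t=\frac{n+p}{\kappa p}$ and $\phi=\mathcal Cg$. Since $1-tg>0$, the formula
$$h_L^p=\mathcal C(1-tg)=1-t\phi$$
defines a symmetric convex body $L$. By Fubini's theorem,
$$\int h_L^p\,d\nu=1-t\int g\,\mathcal C\nu=1-t\|g\|_2^2 .$$

Write $h_L=1+w$. By (14), $\|w\|_{C^2}\le C\varepsilon$ and $\|w\|_{H^2}\le C\|g\|_2$. In the formula $|L|/\omega_n=\int h_L\det(\nabla^2h_L+h_LI)$, the terms of degree at least three in $w$ are therefore $O(\varepsilon\|g\|_2^2)$. The remaining terms are given by the mixed volume expansion:
$$\frac{|L|}{\omega_n}=1+n\int w-\frac n2\int\big(|\nabla w|^2-(n-1)w^2\big)+O(\varepsilon\|g\|_2^2).$$
Substitute $w=-\frac tp\phi-\frac{(p-1)t^2}{2p^2}\phi^2+O(|\phi|^3)$ and $\nabla w=-\frac tp(1+O(\varepsilon))\nabla\phi$. Since $\int\phi=0$,
$$\frac{|L|}{\omega_n}=1-\frac{nt^2}{2p^2}\sum_{\ell}\gamma_\ell\|g_\ell\|_2^2+O(\varepsilon\|g\|_2^2).$$

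Rescale $L$ to volume $\omega_n$ and use (13):
$$\mathcal V(\nu)\le1-t\|g\|_2^2+\frac{t^2}{2p}\sum_\ell\gamma_\ell\|g_\ell\|_2^2+C\varepsilon\|g\|_2^2\le1-\Big(\frac t2-C\varepsilon\Big)\|g\|_2^2 .$$
The leading coefficient in (15) is $\kappa t/2$. For a sufficiently small fixed $\varepsilon$, we conclude that
$$1-\mathcal E(\nu)\le\frac{1+\kappa}2(1-\mathcal V(\nu)),\qquad 1-\mathcal V(\nu)\ge\frac t4\|g\|_2^2 .$$
These imply both assertions when $\|g\|_\infty\le\varepsilon$.

**Step 3: the remaining measures.** The set $\mathcal I$ is weakly compact. The map $\nu\mapsto\mathcal C\nu$ is continuous into the strictly positive functions in $C(S)$, so $c\le\mathcal C\nu\le C$. Thus $\mathcal E$ is continuous on $\mathcal I$. Also $\mathcal V$ is upper semicontinuous, being an infimum of continuous functions. It therefore suffices to show that $\mathcal E(\nu)>\mathcal V(\nu)$ whenever $\mathcal C\nu\not\equiv1$. For then $\mathcal E-\mathcal V\ge c$ on the compact set where $\|g\|_\infty\ge\varepsilon$, and both assertions follow there.

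We use the centroid body construction of [HJM, Ng]. Let $M_\nu$ be the star body with radial function

$$\rho_\nu=\big(\mathcal E(\nu)/\mathcal C\nu\big)^{1/p}.\tag{16}$$

Then $|M_\nu|=\omega_n$ and $\int h_{\Gamma_pM_\nu}^p\,d\nu=\int\rho_\nu^{n+p}\,\mathcal C\nu=\mathcal E(\nu)$. By the $L_p$ Busemann–Petty inequality, $\mathcal V(\nu)<\mathcal E(\nu)$ unless $M_\nu$ is an origin-symmetric ellipsoid.

In that case $\mathcal C\nu=P^{p/2}$ for a positive quadratic form $P$. Since $\mathcal C\nu$ has no component of degree two,
$$\int P^{p/2}\Big(P-\int P\Big)=0 .$$
As $s\mapsto s^{p/2}$ is strictly increasing, $P$ is constant on $S$. Hence $\mathcal C\nu\equiv1$. ∎

We use the following standard fact twice. If a finite measure $\nu$ is not supported on a great subsphere, then $T\mapsto\int|T^t\theta|^pd\nu$ is proper on $SL(n)$ and attains its minimum. If the identity is a minimizer, then $\nu/\nu(S)\in\mathcal I$. To see this, differentiate along $e^{sX}$ with $X$ symmetric and traceless.

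**Proof of Theorem 3.** The upper bound follows from $\mathcal E_p\le I_p$ and affine invariance.

No directional derivative of $f$ vanishes identically, since $f\ne0$ and its level sets have finite measure. Also $I_p(f\circ T)=\int|T^t\theta|^pd\nu_f$. After a linear change of variables and multiplication of $f$ by a constant, we may thus assume that $I_p(f)=\min_TI_p(f\circ T)=1$. Then $\nu_f\in\mathcal I$.

The anisotropic Pólya–Szegő inequality [AFTL] states that $\int h_L^p\,d\nu_f\ge I_p(f^\star)$ for every symmetric convex body $L$ of volume $\omega_n$. It extends to our class of functions by truncation, and for $p=1$ it follows from the coarea formula and Wulff's inequality. So $\mathcal V(\nu_f)\ge I_p(f^\star)$. Proposition 8, with $c\le1$, gives
$$\mathcal E_p(f)\ge(1-c)\mathcal V(\nu_f)+c\ge(1-c)I_p(f^\star)+c.\qquad∎$$

**Proof of the inequalities in Corollary 4.** The Euclidean versions have $I_p$ in place of $\mathcal E_p$ and balls in place of ellipsoids, including in the definition of $A$. They are known: (i) is [FMP08], (ii) is [FMP07], and (iii) is [BDV, FuZ]. The capacitary version is [DMM, Mu]; see [MS] for its formulation for compact sets.

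By Theorem 3, each admissible $f$ satisfies
$$\mathcal E_p(f)\ge(1-c)I_p(f^\star)+cI_p(f\circ T)$$
for some $T\in SL(n)$. Apply the sharp Euclidean inequality to the first term and its quantitative version to the second. Since $T$ preserves volume and maps balls to ellipsoids, the claims follow. ∎

**Proof of Theorem 2(c), and of (d) for $\delta_{\Gamma,p}$.** Let $M$ be a star body with $|M|=\omega_n$ and radial function $\rho$. Put $L=\Gamma_pM$ and $r=(|L|/\omega_n)^{1/n}\ge1$.

The $L_p$ mixed volume $V_p(L,Q)=\frac1n\int h_Q^ph_L^{1-p}dS_L$ satisfies $V_p(TL,B)=V_p(L,T^{-1}B)$ for $T\in SL(n)$. Apply to $M$ a map that minimizes this quantity. Then the probability measure $\nu$ proportional to $h_L^{1-p}S_L$ belongs to $\mathcal I$.

The $L_p$ Minkowski inequality $V_p(L,Q)\ge|L|^{1-p/n}|Q|^{p/n}$ shows that $L/r$ attains $\mathcal V(\nu)$. With $\rho_\nu$ from (16) and $x=\rho/\rho_\nu$, we get
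$$r^p\mathcal V(\nu)=\int h_L^p\,d\nu=\int\rho^{n+p}\,\mathcal C\nu=\mathcal E(\nu)\int x^{n+p}\rho_\nu^n .$$
For all $x\ge0$,
$$x^{n+p}\ge1+\frac{n+p}n(x^n-1)+c(x-1)^2.$$
Moreover $\int x^n\rho_\nu^n=\int\rho_\nu^n=1$, and $\mathcal E(\nu)$ and $\rho_\nu$ lie between positive constants. Therefore
$$r^p-1\ge(r^p-1)\mathcal V(\nu)\ge\mathcal E(\nu)-\mathcal V(\nu)+c\|\rho-\rho_\nu\|_2^2 .$$
By Proposition 8 and (16), $\mathcal E(\nu)-\mathcal V(\nu)\ge c\|\mathcal C\nu-1\|_2^2\ge c\|\rho_\nu-1\|_2^2$.

Since $A$ and $d$ are bounded, we may assume that $\delta_{\Gamma,p}(M)=r^n-1$ is small. Then

$$\delta_{\Gamma,p}(M)\ge c\|\rho-1\|_2^2.\tag{17}$$

Part (d) follows from
$$A(M)\le\int|\rho^n-1|=2\int(1-\rho^n)_+\le2n\|\rho-1\|_2.$$
If $M$ is convex, smallness of $|M\triangle B|$ forces $\eta=\|\rho-1\|_\infty\le1/2$. Lemma 5 then gives $\|\rho-1\|_2^2\ge c\eta^{2+(n-1)/2}$. Since $d(M)\le C\eta$, (17) proves (c). ∎

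## 6. Optimality

Let $s(\theta)$ be the spherical distance from $\theta$ to the set of signed coordinate vectors. Fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ near $0$ and vanishes on $[1/2,\infty)$. For a large fixed $R$ and $\eta\to0$, consider

$$u_1=\eta\chi(s),\qquad u_2=\eta\chi(s)\frac{\log(s^2+\eta)}{\log\eta},\qquad u_3=\eta\chi\Big(\frac s{R\sqrt\eta}\Big).$$

Each $u=u_i$ has minimum $0$, maximum $\eta$ and small $C^2$ norm. For $u_2$, the last assertion follows from
$$|\nabla^ju_2|\le\frac{C\eta}{|\log\eta|}(s^2+\eta)^{-j/2}\qquad(j=1,2).$$
Thus $1+u$ is the radial function of a convex body $K$ with the symmetries of the cube.

**Distances.** Since $K=-K$, the ellipsoids in the definition of $d(K)$ may be centered at the origin. Averaging their quadratic forms over the symmetry group shows that balls are optimal. Hence $d(K)=\log(1+\eta)$.

For $u=u_1$, every ellipsoid $E$ satisfies $|K\triangle E|\ge c\eta$. Indeed, if $|K\triangle E|\le\eta$, then $\rho_E=1+P+O(\eta^2)$ for a polynomial $P$ of degree at most two. But $\chi(s)$ has positive $L^1$ distance from this finite-dimensional space.

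**Deficits.** We have

$$\delta_S,\delta_k\le C\|u\|_{H^1}^2,\qquad\delta_\Omega\le C\|u\|_{H^2}^2,\qquad\delta_{\Gamma,p}\le C\|u\|_2^2.\tag{18}$$

The first bound is Theorem 1, since a dilate of $K$ is normalized.

For the second, $\Omega(K)$ and $|K|$ are integrals of smooth functions of $(u,\nabla u,\nabla^2u)$. So $\delta_\Omega$ is a linear functional of $u$ plus $O(\|u\|_{H^2}^2)$. The linear functional vanishes because $\delta_\Omega\ge0$.

For the third, rescale so that $\int\rho^n=1$. The inequalities of Urysohn and Jensen give
$$(|\Gamma_pK|/\omega_n)^{p/n}\le\int h_{\Gamma_pK}^p=\int\rho^{n+p}\le1+C\|u\|_2^2 .$$

Direct integration gives, for $j=0,1,2$,
$$\|u_1\|_{H^j}^2\le C\eta^2,\qquad\|u_3\|_{H^j}^2\le C\eta^{(n+3)/2-j}.$$
For $j=1,2$ and $n=2j+1$, it gives $\|u_2\|_{H^j}^2\le C\eta^2/|\log\eta|$. Together with (18), these match every bound in Theorem 2.

**Corollary 4.** Use the bodies $K$ given by $u_1$. Then $K=\Phi_\eta(B)$ for a smooth family of diffeomorphisms, defined for both signs of $\eta$ and equal to the identity outside a fixed annulus.

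Transport the Euclidean optimizer for $B$ by $\Phi_\eta$; in (i) and (ii) this optimizer is a multiple of $1_B$. Its scale-invariant Euclidean quotient is smooth in $\eta$ and minimal at $\eta=0$. So it exceeds its minimum by $O(\eta^2)$. Since $\mathcal E_p\le I_p$, the affine deficits are also $O(\eta^2)$.

On the other hand, $A(K)\ge c\eta$. For (ii), considering $a\le1/2$ and $a>1/2$ separately gives
$$\int_{\mathbb R^n}|1_K-a1_E|^{n'}dx\ge c\min\{|K|,|K\triangle E|\}\ge c\eta .$$
Thus the exponent $2$ cannot be lowered. ∎
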